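\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[dvipsnames]{xcolor}
\usepackage{tikz}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\tD}{\widetilde{\Delta}}
\newcommand{\defn}[1]{{\bf \textcolor{blue}{#1}}}

\begin{document}

\title{Uniqueness without Ergodicity on Grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liggett (1985) asked whether an interacting particle system with a unique invariant measure must be ergodic. For finite-range systems on $\Z$ the answer is yes (Mountford 1995, Ram\'irez and Varadhan 1996). The known continuous-time counterexamples (Jahnel and K\"ulske 2014, K\"oppl and Jahnel 2024) have infinite range, and their uniqueness is proved among translation-invariant measures.

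We give a counterexample with finitely many states per site and translation-invariant rates of finite range. It is an explicit system of coalescing particles on $\Z^d$ with the following properties.
\begin{itemize}
\item In every dimension $d\ge 2$, the point mass at the empty configuration is the only invariant measure, translation-invariant or not.
\item In every dimension $d\ge 10$, the law of the process fails to converge for a dense $G_\delta$ set of initial configurations.
\end{itemize}
The second property rests on the mechanism behind Gaussian broadcast on grids (Jiradilok and Mossel 2024). Collisions between the particles carry out noisy linear averaging on a graded poset. In high dimension the accumulated error stays bounded, so particles that start arbitrarily far away can reach the origin at a prescribed time.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}
A Markov process is called ergodic if it has a unique invariant measure and converges to it from every initial law. For a continuous-time chain on a finite set, the first condition implies the second. Problem~4 in Chapter~I of Liggett's book \cite{Lig85} asks whether the same is true of interacting particle systems. In 2012 Liggett listed it among the problems of the book that remained open and of interest \cite{Lig12}.

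In discrete time the implication is false: Chassaing and Mairesse \cite{CM11} found a probabilistic cellular automaton on $\Z$ with a unique invariant measure and an orbit of period two. Such an example relies on the global clock of the automaton. In continuous time there is no such clock, and on $\Z$ none can be built. Mountford \cite{Mou95} and Ram\'irez and Varadhan \cite{RV96} proved that every weak limit point of a one-dimensional finite-range system is invariant, so there uniqueness does imply ergodicity.

The closest earlier work is that of Jahnel and K\"ulske \cite{JK14}. Following a proposal of Maes and Shlosman \cite{MS11}, they discretized a rotating XY model in dimension $d\ge3$. They obtained a system with a periodic orbit and a unique translation-invariant invariant measure. K\"oppl and Jahnel \cite{KJ24} extended this to $d=1,2$ using long-range XY models. The rates in all of these examples depend on infinitely many sites, and the uniqueness statements do not cover measures that are not translation-invariant.

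In this paper we answer Liggett's question in the negative for finite-range, translation-invariant systems on $\Z^d$ with $d\ge10$. Uniqueness holds among all probability measures. The example has no nontrivial periodic orbit. Instead, a bounded window that is almost always empty becomes occupied, with probability close to one, at a sparse sequence of deterministic times.

The main idea comes from the infinite model of Jiradilok and Mossel \cite{JM24}. There, each vertex of a graded grid with $D$-dimensional layers averages its parents and adds noise. The variance at a vertex is a sum of squared path weights, to which the layer $j$ steps back contributes about $j^{-D/2}$. The signal therefore survives when $D\ge3$. We use this to transmit the \emph{time}. Two obstacles have to be overcome.
\begin{itemize}
\item {\em Storage.} A site has finitely many states, and any structure that can stay in place indefinitely would produce a second invariant measure. We store real numbers as the heights of particles that never stop moving. Each vertical line carries a floor, a ceiling, and a ball that bounces between them.
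\item {\em Linearity.} The sum of squared path weights controls the error only if the averaging is linear. We compute averages by collisions, whose positions are exactly linear in the incoming data and in martingale noise. Collisions happen in the intended order with high probability only when the gap between floor and ceiling is large. At the end, however, the gap must be bounded. We therefore let it shrink by one unit per round.
\end{itemize}
The round that lies $j$ steps before the end has noise of variance of order $j$. An error in the gap during that round changes the final time by about $j$ times as much. The series $\sum_j j^{-D/2}$ of \cite{JM24} is thus replaced by $\sum_j j^{3-D/2}$, which converges when $D=d-1\ge9$.

\subsection{Other related models and results}
Noisy linear averaging on a lattice goes back to Hammersley's harnesses \cite{Ham67}. Finding a midpoint with two signals whose speeds are in ratio $1:3$ is a classical device from the firing squad problem (see \cite{Min67}). Computing with colliding lines, including constructions that shrink to a point, is the subject of signal machines \cite{DL06}; these are deterministic. The use of merging particles to force uniqueness appears in \cite{CM11}. In the opposite direction, Jahnel and K\"oppl \cite{JK25} exclude periodic orbits for short-range reversible systems with positive rates in dimensions one and two.

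The systems of \cite{JK14,KJ24} are locally irreducible. Ours is not, since the empty configuration is absorbing. We do not settle the problem for strictly positive rates, or in dimensions $2\le d\le9$; see Section~\ref{s:open}.

\section{Formal Definitions and Main Results}\label{s:defns}
\subsection{Preliminaries}
\subsubsection{Particle Systems}
Let $\Sigma$ be a finite set and give $\Omega=\Sigma^{\Z^d}$ the product topology. A \defn{finite-range system} is specified by finitely many transitions together with all of their translates. Each transition reads and changes a bounded set of sites, at a rate that depends only on those sites. We use the following standard facts from \cite[Ch.~I]{Lig85}. Such a system defines a Feller semigroup $S(t)$ with generator $\mathcal L$. A probability measure $\nu$ is invariant if and only if $\int\mathcal Lf\,d\nu=0$ for every local function $f$.

\begin{definition}
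The system is \defn{ergodic} if it has a unique invariant measure $\nu$ and $\mu S(t)\to\nu$ weakly for every probability measure $\mu$ on $\Omega$.
\end{definition}

We write $A\ll B$ if $A$ is at most $B$ times a constant depending only on $d$.

\subsubsection{The Model}\label{subsubsec:model}
Let $d\ge2$ and $D=d-1$. We write a site as $(x,h)$, where $x\in\Z^D$ is its \defn{column} and $h\in\Z$ is its \defn{height}. Let $e_1,\dots,e_D$ be the standard basis of $\Z^D$. Define vectors $u_r$, indexed by $r\in\Z/2D\Z$, by
\[
u_{2a-1}=e_a,\qquad u_{2a}=-e_a\qquad(1\le a\le D).
\]

There are three \defn{kinds} of particles: floors, ceilings and balls. A site holds at most one particle of each kind. Each particle carries
\begin{itemize}
\item a \defn{name}, which never changes: $\sF$ or $\sF'$ for a floor, $\sC$ or $\sC'$ for a ceiling, and $\sB$ or $\sB'$ for a ball;
\item a \defn{class} $r\in\Z/2D\Z$; and
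\item a row of Table~\ref{table:program} that contains its name. We say that the particle is \defn{waiting} for this row.
\end{itemize}
The rows containing a given name, read from top to bottom and then cyclically, form the \defn{itinerary} of that name. The \defn{velocity} of a particle is the number assigned to it by the row of its itinerary that precedes the row it is waiting for. For example, a particle $\sB$ waiting for row~1 has velocity $1$, assigned by row~11. All velocities lie in $[-3,3]$.

\begin{table}[ht]
\begin{center}
\def\arraystretch{1.15}
\begin{tabular}{|c|c|c||c|}
\hline
row & particles & new velocities & $(\tau,\chi)$\\
\hline
$1$ & $\sB,\ \sF'$ & $2,\ -1$ & $(6,6)$\\
$2$ & $\sF,\ \sF'$ & $0,\ 0$ & $(9,3)$\\
$3$ & $\sB,\ \sB'$ & $1,\ 3$ & $(9,12)$\\
$4$ & $\sB',\ \sC$ & $3,\ 1$ & $(11,18)$\\
$5$ & $\sB',\ \sC'$ & $-3,\ -3$ & $(13,24)$\\
$6$ & $\sC,\ \sC'$ & $0,\ 0$ & $(14,21)$\\
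$7$ & $\sB,\ \sB'$ & $1,\ 1$ & $(15,18)$\\
\hline
$8$ & $\sB,\ \sC$ & $-1,\ 0$ & $(18,21)$\\
$9$ & $\sB,\ \sF$ & $1,\ 0$ & $(36,3)$\\
$10$ & $\sB,\ \sC$ & $-1,\ 0$ & $(54,21)$\\
$11$ & $\sB,\ \sF$ & $1,\ 1/3$ & $(72,3)$\\
\hline
$8'$ & $\sB',\ \sC'$ & $-1,\ 1/6$ & $(18,21)$\\
$9'$ & $\sB',\ \sF'$ & $4/3,\ 1/6$ & $(36,3)$\\
$10'$ & $\sB',\ \sC'$ & $-1,\ 0$ & $(54,27)$\\
$11'$ & $\sB',\ \sF'$ & $2/3,\ 0$ & $(72,9)$\\
\hline
\end{tabular}
\end{center}
\medskip
\caption{The collision rules. The last column is not part of the definition; it is used in Lemma~\ref{l:nominal}.}\label{table:program}
\end{table}

\begin{definition}
Two particles are \defn{in position} if the following hold.
\begin{itemize}
\item They bear the two names in some row, both are waiting for that row, and they have the same class $r$.
\item If exactly one name is primed, then the column of the primed particle is the column of the other plus $u_r$. Otherwise the two columns are equal.
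\item Their heights are equal, except in row~5, where $\sB'$ must be exactly four units below $\sC'$.
\end{itemize}
\end{definition}

The dynamics is as follows. A particle of velocity $v$ jumps from $(x,h)$ to $(x,h+1)$ at rate $10+v$. If $(x,h+1)$ already holds a particle of the same kind, then the jumping particle is deleted. Otherwise, if the jump puts it in position with another particle, then the two \defn{meet} as part of the same transition: each starts waiting for the next row of its itinerary. A particle that completes the last row of its itinerary also lowers its class by one.

A particle is in position with at most one other, so this rule is unambiguous. It defines a finite-range system, in which a transition changes at most three sites. Particles never change column, and they jump at rates between $7$ and $13$.

\subsection{Main Results}
Let $\varnothing$ denote the configuration with no particles.

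\begin{theorem}\label{thm:unique}
For every $d\ge2$, the only invariant measure of the model is $\delta_\varnothing$.
\end{theorem}
Section~\ref{s:unique} contains the proof of Theorem~\ref{thm:unique}.

Let $f_R$ be the indicator of the event that the window $\{0\}\times[-R,R]$ contains a particle.

\begin{theorem}\label{thm:return}
Let $d\ge10$. For every $\delta>0$ there is an integer $R$ such that
\[
\limsup_{t\to\infty}S(t)f_R(\eta)\ge1-\delta
\]
for all $\eta$ in a dense $G_\delta$ subset of $\Omega$.
\end{theorem}
Theorem~\ref{thm:return} is proved in Section~\ref{s:return}, after preparation in Sections~\ref{s:schedule} and~\ref{s:broadcast}. Since $f_R$ is continuous and $f_R(\varnothing)=0$, the two theorems give the following.

\begin{corollary}\label{cor:main}
For every $d\ge10$, there is a translation-invariant finite-range system on $\Z^d$, with finitely many states per site, that has exactly one invariant measure and is not ergodic.
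\end{corollary}

\begin{remark}
The model has no nontrivial periodic orbit. If $\mu S(t_0)=\mu$ for some $t_0>0$, then the average of $\mu S(t)$ over $[0,t_0]$ is invariant. It therefore equals $\delta_\varnothing$, which forces $\mu=\delta_\varnothing$.
\end{remark}

\subsubsection{Summary}
Table~\ref{table:summary} compares Corollary~\ref{cor:main} with earlier results.

\begin{table}[ht]
\begin{center}
\def\arraystretch{1.3}
\begin{tabular}{|c|c|c|l|}
\hline
time & range & dimension & answer\\
\hline
discrete & finite & $d=1$ & no \cite{CM11}\\
continuous & infinite & $d\ge1$ & no, if only translation-invariant\\
 & & & measures are counted \cite{JK14,KJ24}\\
continuous & finite & $d=1$ & yes \cite{Mou95,RV96}\\
continuous & finite & $2\le d\le9$ & not decided here\\
continuous & finite & $d\ge10$ & no (Cor.~\ref{cor:main})\\
\hline
\end{tabular}
\end{center}
\medskip
\caption{Does a unique invariant measure imply ergodicity?}\label{table:summary}
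\end{table}

\section{Uniqueness of the Invariant Measure}\label{s:unique}
The argument in this section does not use the details of Table~\ref{table:program}.

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Clearly $\delta_\varnothing$ is invariant. Let $\nu$ be any invariant measure. Fix a column and a kind, and consider only the particles of that kind in that column. Under $\nu$, let $\rho_h$ be the probability that height $h$ is occupied. Let $\varphi_h$ be the mean rate of jumps from $h$, and let $\kappa_h$ be the mean rate of those jumps from $h$ that end in a deletion. Then $7\rho_h\le\varphi_h\le13\rho_h$. Invariance, applied to the indicator that height $h+1$ is occupied, gives
\[
\varphi_{h+1}=\varphi_h-\kappa_h .
\]
Hence $\varphi_h$ is nonincreasing in $h$, and
\begin{equation}\label{eq:kappa}
\sum_{h\in\Z}\kappa_h\le13 .
\end{equation}

Suppose that $\rho_{h_0}>0$ for some $h_0$. Then $\rho_h\ge a:=\varphi_{h_0}/13>0$ for all $h\le h_0$. Choose an integer $n\ge2/a$, and let $I$ be any interval of $n$ heights below $h_0$. The number $N$ of particles in $I$ satisfies
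\[
2\le\bbE N\le1+n\,\bbP(N\ge2),
\]
so $\bbP(N\ge2)\ge1/n$.

Generate the jumps by Poisson clocks of rate $13$, one for each site and kind, with independent marks uniform in $[0,13]$. A ring causes a jump if a particle is present and the mark is at most its rate. Suppose that at time $0$ there are consecutive particles at heights $h<h'$ in $I$. Consider the event that during $[0,1]$ the clocks at $h,h+1,\dots,h'-1$ ring once each, in this order and with marks at most $7$, and that no other clock in $I$ rings. Its probability is at least some $c(n)>0$. On this event the lower particle is deleted.

By stationarity, $\sum_{h\in I}\kappa_h$ is the expected number of deletions caused by jumps from $I$ during $[0,1]$. It is therefore at least $c(n)/n$. There are infinitely many disjoint intervals $I$, which contradicts \eqref{eq:kappa}. Thus $\rho_h=0$ for every height, column and kind, and $\nu=\delta_\varnothing$.
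\end{proof}

\section{The Noiseless Schedule}\label{s:schedule}
From here through Section~\ref{s:broadcast} we work in a moving frame: a particle at lattice height $h$ at time $t$ is said to have height $h-10t$. In this frame the mean drift of a particle is its velocity.

\subsection{The Poset of Meetings}\label{subsec:poset}
Call a column \defn{even} or \defn{odd} according to the sum of its coordinates. Let $K$ be a positive multiple of $3$, and let $z_K$ be an integer. We define a configuration $\eta^K$ whose particles lie in the columns with $|x|_1\le K$.
\begin{itemize}
\item Each even column has particles $\sF$ and $\sB$ at height $z_K$, and a particle $\sC$ at height $z_K+K$.
\item Each odd column has particles $\sF'$ and $\sB'$ at height $z_K+K/3$, and a particle $\sC'$ at height $z_K+4K/3$.
\end{itemize}
Every particle has class $K$ and is waiting for the first row of its itinerary. No column has two particles of the same kind, so no particle is ever deleted.

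We call the first pass of a particle through its itinerary \defn{round} $K$, the next pass round $K-1$, and so on. In round $k$ the columns are grouped into the \defn{pairs} $\{x,x+u_k\}$ with $x$ even. A \defn{meeting} is a triple consisting of a round, a pair of that round, and a row.

Two particles can meet only when they are in the same round. Indeed, for a given particle, row and class, there is only one possible partner. Each time they meet, both advance. They have therefore always performed that row in that class equally often, and both started in round $K$.

A \defn{segment} is the part of the motion of a particle between two consecutive meetings of its itinerary, or between time $0$ and its first meeting. Exactly two segments end at each meeting, and we assign them to the round of that meeting. The segments generate a partial order on the meetings. We regard this poset as defined on all of $\Z^D$, whether or not its meetings actually take place. One checks from Table~\ref{table:program} that
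\begin{equation}\label{eq:slopes}
\text{the velocities of the two segments ending at a meeting differ by at least $1$.}
\end{equation}

\subsection{One Round}
In the \defn{noiseless dynamics}, we replace each segment by a straight line whose slope is its velocity. A meeting is placed at the intersection of its two lines. In row~5 it is placed at the time when $\sB'$ is four units below $\sC'$, and its height is that of $\sC'$. By \eqref{eq:slopes}, these rules give affine formulas for all meetings, which make sense for arbitrary real input.

The \defn{entry data} of a column for round $k$ is the triple $(T,z,s)$ defined as follows. The point $(T,z)$ is the time and height of its meeting in row $11$ or $11'$ of round $k+1$. The number $z+s$ is the height of its meeting in row $10$ or $10'$ of that round. For $k=K$ we take $T=0$ and use the initial heights. Ceilings enter a round with velocity $0$, so the entry data determine the three lines on which the particles of the column begin the round.

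\begin{lemma}\label{l:round}
Suppose that the even and odd columns of a pair have entry data $(T,z,s)$ and $(T',z',s')$, and let $(\bar T,\bar z,\bar s)$ be the average of these triples. Put $w=0$ for the even column and $w=1/6$ for the odd column. In the noiseless dynamics, the entry data of each column for the next round is
\[
\bigl(\bar T+4(\bar s-1),\ \ \bar z+2w(\bar s-1),\ \ \bar s-1\bigr).
\]
\end{lemma}
\begin{proof}
\underline{Rows 1 and 2.} The ball $\sB$ reaches $\sF'$ at time $t_1=T+z'-z$. The floors then follow the lines $z+(t-T)/3$ and $z'-(t-t_1)$. These cross at time $T+\frac32(z'-z)$ and height $\bar z$. Both floors stop there.

\underline{Row 3.} The balls $\sB'$ and $\sB$ leave height $z'$ at times $T'$ and $t_1$, with velocities $2/3$ and $2$. They meet at time $t_1+(t_1-T')/2$ and height $z'+t_1-T'$. The line of slope $1$ through this point is
\[
t\mapsto t+z'-\tfrac12(t_1+T')=\bar z+t-\bar T .
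\]
The ball $\sB$ stays on this line until row~8.

\underline{Rows 4, 5 and 6.} Write $c=z+s$ and $c'=z'+s'$. Let $t_4$ be the time at which $\sB'$, now with velocity $3$, reaches $\sC$. Row~5 takes place at time $t_5=t_4+(c'-c-4)/3$. The ceilings then follow the lines $c+(t-t_4)$ and $c'-3(t-t_5)$. Whatever the value of $t_4$, these cross at height $(c+c')/2-1=\bar z+\bar s-1$. Both ceilings stop there.

\underline{Row 7.} The ball $\sB'$ joins the line of $\sB$.

\underline{The remaining rows.} Put $\sigma=\bar s-1$. Each column now has its floor at $\bar z$, its ceiling at $\bar z+\sigma$, and its ball on the line $\bar z+t-\bar T$. The ball makes four bounces, leaving the first three with velocities $-1$, $1+2w$ and $-1$. The ceiling has velocity $w$ between the first and third bounces, and the floor has velocity $w$ between the second and fourth. The bounces therefore occur at
\[
(\bar T+\sigma,\ \bar z+\sigma),\quad(\bar T+2\sigma,\ \bar z),\quad(\bar T+3\sigma,\ \bar z+\sigma+2w\sigma),\quad(\bar T+4\sigma,\ \bar z+2w\sigma).
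\]
The last two points give the claimed entry data.
\end{proof}

\begin{figure}[ht]
\begin{center}
\begin{tikzpicture}[x=0.15cm,y=0.15cm]
\draw[thick] (0,0)--(6,6)--(9,12)--(18,21)--(36,3)--(54,21)--(72,3);
\draw[thick] (0,0)--(9,3)--(72,3);
\draw[thick] (0,18)--(11,18)--(14,21)--(72,21);
\draw[thick,dashed,blue] (0,6)--(9,12)--(13,24)--(15,18)--(18,21)--(36,3)--(54,27)--(72,9);
\draw[thick,dashed,blue] (0,6)--(6,6)--(9,3)--(36,3)--(72,9);
\draw[thick,dashed,blue] (0,24)--(13,24)--(14,21)--(18,21)--(54,27)--(72,27);
\node[left] at (0,0) {$\sF,\sB$};
\node[left,blue] at (0,6) {$\sF',\sB'$};
\node[left] at (0,18) {$\sC$};
\node[left,blue] at (0,24) {$\sC'$};
\end{tikzpicture}
\end{center}
\caption{One round for a pair of columns, with time running to the right. The columns first average their data. They then separate again, ready for new partners.}\label{fig:round}
\end{figure}

\subsection{All Rounds}
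We use the word \defn{nominal} for the times, heights and lines of the noiseless dynamics on all of $\Z^D$, started from the entry data of $\eta^K$. For $k\le K$ put
\[
T_k=2K(K-1)-2k(k-1),\qquad z_k=z_K+\tfrac1{12}\bigl(K(K+1)-k(k+1)\bigr).
\]

\begin{lemma}\label{l:nominal}
\begin{itemize}
\item[(a)] The nominal entry data for round $k$ is $(T_k,z_k,k)$ in even columns and $(T_k,z_k+k/3,k)$ in odd columns.
\item[(b)] There is an absolute constant $k_1$ such that, for $k_1\le k\le K$, every segment of round $k$ has nominal duration between $k/19$ and $3k$.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf (a)} This holds for $k=K$. It passes from $k$ to $k-1$ by Lemma~\ref{l:round}, since $T_{k-1}=T_k+4(k-1)$ and $z_{k-1}=z_k+k/6$.

{\bf (b)} By (a), the nominal position of a meeting of round $k$ is $(T_k,z_k)$ plus an affine function of $k$ that depends only on the row. To find the coefficient of $k$, we replace the offset $4$ in row~5 by $0$ and run one round from the entry data $(0,0,18)$ and $(0,6,18)$. This gives the last column of Table~\ref{table:program}, drawn in Figure~\ref{fig:round}. The nominal position is thus
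\[
(T_k,z_k)+\tfrac{k}{18}(\tau,\chi)+O(1).
\]
Floors and balls begin round $k$ at time $T_k$. Ceilings begin it at time $T_k-k$, or at time $T_K$ if $k=K$. Along each itinerary, starting from these times, $\tau$ increases by at least $1$ and at most $36$ at every step. The claim follows.
\end{proof}

\section{Broadcast of the Errors}\label{s:broadcast}
In this section $D\ge9$, and the process starts from $\eta^K$. Fix an integer $k_0$ with $\max(k_1,2)\le k_0<K$. Our goal is the following statement.

\begin{proposition}\label{prop:on-time}
For every $\delta>0$, the integer $k_0$ can be chosen, independently of $K$ and $z_K$, so that the following holds with probability at least $1-\delta/2$. At time $T_{k_0}$, the height of the ceiling of column $0$ is within $k_0/2$ of $z_{k_0}+k_0$.
\end{proposition}

Let $m_*$ be the meeting in row~4 of round $k_0$ for the pair containing column $0$. A meeting is \defn{relevant} if it is at most $m_*$ in the poset. A segment is relevant if it ends at a relevant meeting. A relevant meeting of round $k$ involves only columns with $|x|_1\le k-k_0+1\le K$. Hence all of its particles are present in $\eta^K$, and round $k$ has $\ll k^D$ relevant meetings and segments.

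\subsection{The Noise}
We construct the process from independent Poisson processes $N_e$, one for each segment $e$. If $e$ has velocity $v_e$, then $N_e$ has rate $10+v_e$, and it counts the jumps of the particle from the moment $e$ starts. Put
\[
M_e(u)=N_e(u)-(10+v_e)u .
\]
In the first $u$ units of time on $e$, the height of the particle changes by $v_eu+M_e(u)$. Whether, when and where a meeting $m$ takes place is determined by the processes $N_e$ for the segments ending at meetings $m'\le m$.

Let $k(e)$ denote the round of $e$. If a relevant segment $e$ starts, and has duration $\ell_e\in(0,\infty]$, define its \defn{noise} to be
\[
\xi_e=M_e\bigl(\min(\ell_e,4k(e))\bigr).
\]
For every other segment put $\xi_e=0$. The noises are not independent, but they satisfy the following bound.

\begin{lemma}\label{l:mgf}
For any real numbers $a_e$ with $|a_e|\le1$,
\[
\bbE\exp\Bigl(\sum_e a_e\xi_e\Bigr)\le\exp\Bigl(52\sum_e k(e)\,a_e^2\Bigr),
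\]
where both sums are over the relevant segments.
\end{lemma}
\begin{proof}
List the relevant meetings in an order compatible with the poset. Let $m$ be one of them, in round $k$, and let $e_1,e_2$ be the segments ending at $m$. Condition on the processes $N_e$ for all segments ending at earlier meetings of the list. This determines their noises. It also determines the starting times $t_1,t_2\in[0,\infty]$ and the starting heights of $e_1,e_2$.

Let $\psi(a)=e^a-1-a$ and $\ell_i(t)=\min((t-t_i)_+,4k)$. Under the conditional law,
\[
\prod_{i=1,2}\exp\Bigl(a_{e_i}M_{e_i}(\ell_i(t))-(10+v_{e_i})\,\psi(a_{e_i})\,\ell_i(t)\Bigr)
\]
is a martingale in $t$ with mean $1$, and it is constant after a fixed finite time. The time of $m$, which may be infinite, is a stopping time. Since $0\le\psi(a)\le a^2$ for $|a|\le1$, optional stopping shows that the conditional expectation of $\exp(a_{e_1}\xi_{e_1}+a_{e_2}\xi_{e_2})$ is at most $\exp(13\cdot4k\,(a_{e_1}^2+a_{e_2}^2))$. We apply this to each meeting in turn, from the last to the first.
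\end{proof}

\subsection{The Linear Model}
If a meeting $m$ takes place, let $\Delta_m=(\Delta^{\rm t}_m,\Delta^{\rm h}_m)$ be its actual time and height minus its nominal time and height. Write $o(e)$ for the start of a segment $e$, and put $\Delta_{o(e)}=0$ when this is the initial position. Suppose that $m$ is relevant, and that both segments ending at $m$ have duration at most $4k(e)$. Subtracting the nominal motion from the actual motion gives
\begin{equation}\label{eq:linear}
\Delta^{\rm h}_m-v_e\Delta^{\rm t}_m=\Delta^{\rm h}_{o(e)}-v_e\Delta^{\rm t}_{o(e)}+\xi_e
\end{equation}
for each of the two segments $e$. The offset in row~5 cancels, since it is the same in both motions.

By \eqref{eq:slopes}, these two equations determine $\Delta_m$. We define $\tD_m$, for all meetings $m$, as the solution of \eqref{eq:linear} with zero initial values. Thus $\tD_m$ is a deterministic linear combination of the noises, and it is defined whether or not $m$ takes place. As in \cite{JM24}, we bound it by a sum of squared path weights.

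Fix $\varepsilon=1/500$.

\begin{proposition}\label{prop:tail}
There is $c>0$, depending only on $d$, such that every relevant meeting $m$ of round $k$ satisfies
\[
\bbP\bigl(\|\tD_m\|_\infty>\varepsilon k\bigr)\le4e^{-ck}.
\]
\end{proposition}
\begin{proof}
Let $X_k(x)\in\bbR^3$ be the change in the entry data of column $x$ for round $k$ when every meeting is displaced by $\tD$. Then $X_K=0$. Without the noise terms, \eqref{eq:linear} is the linear part of the noiseless dynamics. If $x^*$ is the partner of $x$ in round $k$, then Lemma~\ref{l:round} gives the recurrence
\begin{equation}\label{eq:rec}
X_{k-1}(x)=(I+J_x)\,\frac{X_k(x)+X_k(x^*)}{2}+W_k(x).
\end{equation}
Here $J_x(T,z,s)=(4s,\,2w_xs,\,0)$ with $w_x\in\{0,1/6\}$. The vector $W_k(x)$ is a linear combination, with bounded coefficients, of the $30$ noises of round $k$ that belong to the pair $\{x,x^*\}$.

Consider the walk that starts at $x$ and, for $i=1,\dots,j$, moves to a uniformly chosen member of its current pair in round $k+i$. Let $p_{k,j}(x,y)$ be the probability that it ends at $y$. Since $J_xJ_y=0$ for all $x,y$, a product of $j$ matrices of the form $I+J_y$ has norm $\ll1+j$. Iterating \eqref{eq:rec}, we obtain
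\[
X_k(x)=\sum_{j=0}^{K-k-1}\sum_{y}A_{k,j}(x,y)\,W_{k+1+j}(y),\qquad\|A_{k,j}(x,y)\|\ll(1+j)\,p_{k,j}(x,y).
\]
Lemma~\ref{l:walk}, proved in Section~\ref{s:walk}, shows that
\[
\sum_y p_{k,j}(x,y)^2\le\max_y p_{k,j}(x,y)\ll(1+j)^{-D/2}.
\]

Now let $m$ belong to the pair $\{x,x^*\}$ in round $k$. Each coordinate of $\tD_m$ is a linear combination, with bounded coefficients, of the coordinates of $X_k(x)$ and $X_k(x^*)$ and the noises of this pair in round $k$. Write such a coordinate as $\sum_eG_e\xi_e$. Each noise enters at most two of the vectors $W$. Hence $|G_e|\ll1$, and
\begin{equation}\label{eq:squares}
\sum_e k(e)\,G_e^2\ll k+\sum_{j\ge0}(k+1+j)(1+j)^{2-D/2}\ll k\sum_{j\ge0}(1+j)^{3-D/2}\ll k .
\end{equation}
The last step is the only place where we use $D\ge9$.

Apply Lemma~\ref{l:mgf} with $a_e=\pm\lambda G_e$, for a small constant $\lambda>0$. With a constant $C$ depending only on $d$, Markov's inequality gives
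\[
\bbP\Bigl(\Bigl|\sum_eG_e\xi_e\Bigr|>\varepsilon k\Bigr)\le2\exp\bigl(-\lambda\varepsilon k+C\lambda^2k\bigr).
\]
We take $\lambda\le\varepsilon/(2C)$ and add the bounds for the two coordinates.
\end{proof}

\subsection{Comparison with the Particle System}
Let $\mathcal G$ be the event that
\begin{itemize}
\item $\|\tD_m\|_\infty\le\varepsilon k$ for every $k$ and every relevant meeting $m$ of round $k$, and
\item $\sup_{u\le4k(e)}|M_e(u)|\le\varepsilon k(e)$ for every relevant segment $e$.
\end{itemize}

\begin{lemma}\label{l:compare}
On $\mathcal G$, every relevant meeting $m$ takes place, and $\Delta_m=\tD_m$. Moreover, on each relevant segment $e$ the particle stays within $9\varepsilon k(e)$ of its nominal line.
\end{lemma}
\begin{proof}
We use induction along the poset. Let $m$ be a relevant meeting of round $k$, with nominal time $\bar t$. By the inductive hypothesis, both segments ending at $m$ start. Their starting times and heights are within $\varepsilon(k+1)\le2\varepsilon k$ of the nominal ones.

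Let each of the two particles follow its process $N_e$ for $4k$ units of time, ignoring the meeting. Since $|v_e|\le3$, its distance from its nominal line is at most
\[
2\varepsilon k+3\cdot2\varepsilon k+\varepsilon k=9\varepsilon k .
\]
We have $21\varepsilon<1/19$. By Lemma~\ref{l:nominal}(b), both of these motions therefore start before $\bar t-19\varepsilon k$ and last beyond $\bar t+19\varepsilon k$.

Let $g(t)$ be the difference between the two heights, minus the difference required for the meeting. The function $g$ is integer-valued, and it changes by $\pm1$ at each jump. By \eqref{eq:slopes}, it stays within $18\varepsilon k$ of a linear function that vanishes at $\bar t$ and has slope at least $1$ in absolute value. Hence $g$ does not vanish up to time $\bar t-19\varepsilon k$, and it has opposite signs at the two times $\bar t\pm19\varepsilon k$. Some jump between these times is the first to make $g$ zero, and $m$ takes place at that jump.

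Both segments then have duration at most $4k$. So \eqref{eq:linear} holds for $\Delta_m$, and $\Delta_m=\tD_m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:on-time}]
Doob's inequality for the exponential martingale of a Poisson process gives
\[
\bbP\Bigl(\sup_{u\le4k}|M_e(u)|>\varepsilon k\Bigr)\le2e^{-c'k}
\]
for an absolute constant $c'>0$. Together with Proposition~\ref{prop:tail}, this yields
\[
\bbP(\mathcal G^c)\ll\sum_{k\ge k_0}k^D\bigl(e^{-ck}+e^{-c'k}\bigr).
\]
The implied constant does not depend on $k_0$, $K$ or $z_K$. We choose $k_0$ so large that $\bbP(\mathcal G^c)\le\delta/2$.

Consider the segment of the ceiling of column $0$ that ends at $m_*$. Its nominal line is horizontal, at height $z_{k_0}+k_0$. It nominally starts at time $T_{k_0}-k_0$ and ends at time $T_{k_0}+11k_0/18$. On $\mathcal G$, Lemma~\ref{l:compare} shows that its actual endpoints are within $2\varepsilon k_0$ of these times. The ceiling is therefore on this segment at time $T_{k_0}$, and its height is within $9\varepsilon k_0\le k_0/2$ of $z_{k_0}+k_0$.
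\end{proof}

\section{Failure of Convergence}\label{s:return}
We now return to lattice heights. Fix $\delta>0$, take $k_0$ from Proposition~\ref{prop:on-time}, and put $R=k_0$. For each multiple $K>k_0$ of $3$, let
\[
t_K=T_{k_0}=2K(K-1)-2k_0(k_0-1),
\]
and choose the integer $z_K$ so that $z_{k_0}+k_0+10t_K\in[0,1)$. Proposition~\ref{prop:on-time} then gives
\begin{equation}\label{eq:hit}
S(t_K)f_R(\eta^K)\ge1-\delta/2 .
\end{equation}
Since $z_K\le z_{k_0}<1-10t_K$, for large $K$ all particles of $\eta^K$ start below height $-9t_K$.

It remains to combine infinitely many of these configurations into one. We first show that finitely many other particles do no harm.

\begin{lemma}\label{l:debris}
Let $\zeta$ be a configuration with finitely many particles. For all sufficiently large $K$,
\[
S(t_K)f_R(\zeta\cup\eta^K)>1-\delta .
\]
\end{lemma}
\begin{proof}
Let $\Lambda$ be the finite set of columns at $\ell^1$-distance at most $1$ from a column used by $\zeta$. Run the processes from $\zeta$ and from $\eta^K$ independently. Their union is a version of the process from $\zeta\cup\eta^K$, up to the first time at which a particle of $\zeta$ comes within five units in height of a particle of $\eta^K$ lying in $\Lambda$.

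At most $3|\Lambda|$ particles of $\eta^K$ lie in $\Lambda$, and this bound does not depend on $K$. For as long as a particle exists, its number of jumps can be coupled between Poisson processes of rates $7$ and $13$. By the law of large numbers, the following hold for all $t\le t_K$, with probability tending to $1$ as $K\to\infty$.
\begin{itemize}
\item Every remaining particle of $\zeta$ has height at least $7t-t_K$.
\item Every particle of $\eta^K$ in $\Lambda$ has height at most $-9t_K+13t+t_K\le7t-2t_K$.
\end{itemize}
On this event the two processes do not interact by time $t_K$. The lemma now follows from \eqref{eq:hit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:return}]
For $n\ge1$, let
\[
U_n=\bigl\{\eta\in\Omega:\ S(t)f_R(\eta)>1-\delta\text{ for some }t\ge n\bigr\}.
\]
The set $U_n$ is open by the Feller property. To see that it is dense, prescribe any pattern on a finite box, and let $\zeta$ be its extension by empty sites. For large $K$, the configuration $\zeta\cup\eta^K$ agrees with this pattern on the box, and it belongs to $U_n$ by Lemma~\ref{l:debris}.

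The space $\Omega$ is compact and metrizable. By Baire's theorem, $\bigcap_nU_n$ is a dense $G_\delta$ set. Each of its elements satisfies the inequality in the theorem.
\end{proof}

\section{An Estimate for the Backward Walk}\label{s:walk}
This section supplies the bound used in the proof of Proposition~\ref{prop:tail}.

\begin{lemma}\label{l:walk}
For all $k$, all $j\ge0$ and all $x,y\in\Z^D$, we have $p_{k,j}(x,y)\ll(1+j)^{-D/2}$.
\end{lemma}
\begin{proof}
We may assume $j\ge1$. Let $Y_0=x,Y_1,\dots,Y_j$ be the walk, and let $b_i\in\{0,1\}$ be the parity of the column $Y_i$. Every pair has one even and one odd member, so $b_1,\dots,b_j$ are independent fair bits. The odd member of a pair in round $k+i$ is the even member plus $u_{k+i}$. Hence $Y_i-Y_{i-1}=(b_i-b_{i-1})u_{k+i}$, and
\[
Y_j=x-b_0u_{k+1}+b_ju_{k+j}+\sum_{i=1}^{j-1}b_i\,(u_{k+i}-u_{k+i+1}).
\]
When $k+i\equiv2a-1\pmod{2D}$, the coefficient of $b_i$ in the sum is $2e_a$. For each $a\in\{1,\dots,D\}$, select $n=\lfloor(j-1)/(2D)\rfloor$ such indices $i$, and condition on all the bits that were not selected. Then $Y_j$ is a fixed vector plus $2(Z_1,\dots,Z_D)$, where the $Z_a$ are independent $\operatorname{Bin}(n,1/2)$ variables. Each $Z_a$ takes any given value with probability at most $(n+1)^{-1/2}$. Thus
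\[
p_{k,j}(x,y)\le(n+1)^{-D/2}\le(j/2D)^{-D/2},
\]
which proves the lemma.
\end{proof}

\section{Open Questions}\label{s:open}

\subsection{Lower dimensions}
What is the smallest $d$ for which Corollary~\ref{cor:main} holds? It lies between $2$ and $10$. Our bound comes from the factor $j^3$ in \eqref{eq:squares}, and we have no reason to think that it is sharp. For the present model, it would be interesting to know whether the process is ergodic when $d\le9$.

\subsection{Positive rates}
Is there a finite-range example in continuous time in which every site changes to every state at a positive rate? Our construction does not tolerate such noise, since each particle has to keep its name and its place in its itinerary for a very long time.

\subsection{Translation-invariant initial laws}
The configurations built in Section~\ref{s:return} are far from translation-invariant. Can a finite-range system have exactly one invariant measure and still fail to converge from a translation-invariant initial law?

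\subsection{Spin systems}
A transition of our model may change three sites at once. Is there an example on $\{0,1\}^{\Z^d}$ in which one spin flips at a time? Encoding our states in blocks of spins does not immediately work, because a frozen block structure would create further invariant measures.

\end{document}
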